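\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\sll{\mathfrak{sl}_2}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ind}{Ind}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A polylogarithmic version of Serre's open image theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field $K$ of degree $d$. By Serre's open image theorem, the adelic Galois image of $E$ has finite index in $\GL_2(\widehat{\Z})$. We prove that the index is at most $(2+\log R)^{C(d)}$, where $R$ is the product of the primes that ramify in $K$ or lie below a prime of bad reduction, and $C(d)$ is effectively computable. The bound involves neither the height of $E$ nor the class number of $K$. The recently obtained zero-free half-plane for Hecke $L$-functions takes the place of the generalized Riemann hypothesis.
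\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, and write $G_K$ for the absolute Galois group of $K$. After a choice of bases, the action of $G_K$ on the $\ell$-torsion $E[\ell]$, on the Tate module $T_\ell(E)$, and on the full torsion subgroup gives the \textit{mod $\ell$}, \textit{$\ell$-adic}, and \textit{adelic Galois representations}
\[
\bar\rho_{E,\ell}\colon G_K\longrightarrow \GL_2(\F_\ell),\qquad
\rho_{E,\ell}\colon G_K\longrightarrow \GL_2(\Z_\ell),\qquad
\rho_{E}\colon G_K\longrightarrow \GL_2(\widehat\Z).
\]
We write $d_K$ for the absolute value of the discriminant of $K$, and $N_E$ for the norm of the product of the primes at which $E$ has bad reduction. The product of the primes dividing an integer $n$ is denoted by $\rad n$.

Assume that $E$ has no complex multiplication over $\overline{\Q}$. Serre \cite{Se72} proved that the index
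\[
I(E)\coloneqq[\GL_2(\widehat\Z):\rho_E(G_K)]
\]
is finite. In particular, there is a least positive integer $c(E)$ such that $\bar\rho_{E,\ell}$ is surjective for all $\ell>c(E)$. His uniformity question asks whether $c(E)$ is bounded in terms of $K$ alone.

There are two kinds of effective results. The first is in terms of the Faltings height $h_E$. Masser and W\"ustholz \cite{MW93} bounded the primes $\ell$ for which the image of $\bar\rho_{E,\ell}$ does not contain $\SL_2(\F_\ell)$ by a polynomial in $h_E$ and $[K:\Q]$. Lombardo \cite{Lo15} did the same for $I(E)$, and over $\Q$ the exponent has been lowered to $2+\varepsilon$ in \cite{Fu24,BFL26}. The uniform Szpiro conjecture predicts that $h_E\ll_{[K:\Q]}\log(2d_KN_E)$, but the available estimates for $h_E$ are exponentially weaker than this.

The second kind is in terms of the primes of bad reduction. Over $\Q$, Kraus \cite{Kr95} and Cojocaru \cite{Co05} gave bounds for $c(E)$ that are polynomial in $N_E$. Under the generalized Riemann hypothesis (GRH), Serre \cite{Se81} obtained $c(E)\ll(\log N_E)^{1+\varepsilon}$, and Mayle and Wang \cite{MW21} proved the explicit bound
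\[
c(E)\le 964\log\rad(2N_E)+5760 .
\]
Over a fixed number field, again under GRH, Larson and Vaintrob \cite{LV14b} proved that $c(E)\ll_K\log 2N_E$ with an ineffective constant. Mayle and Wang ask for an extension of their theorem to number fields; some quadratic fields are treated in \cite{RBKM26}. Less is known about the index. Zywina's conditional bound over $\Q$ \cite{Zy11} has an exponent that grows with the number of bad primes. Similarly, the conditional bound in \cite{LV14b} for the product of the non-surjective primes is exponential in the number of additive primes.

Our main result is a bound for the whole index that is polylogarithmic in both $N_E$ and $d_K$. Up to the value of the exponent, it is the bound that Lombardo's theorem would give if the uniform Szpiro conjecture were known.

\begin{theorem}\label{main}
For each $d\ge1$ there is an effectively computable constant $C(d)$ with the following property. If $K$ is a number field of degree $d$ and $E/K$ is an elliptic curve without complex multiplication, then
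\[
[\GL_2(\widehat\Z):\rho_E(G_K)]\le\bigl(2+\log\rad(d_KN_E)\bigr)^{C(d)}.
\]
\end{theorem}

For the largest non-surjective prime over a fixed field, we obtain a small exponent.

\begin{theorem}\label{largest}
There are an absolute constant $C_0$ and, for each number field $K$, a constant $B_K$, all effectively computable, such that
\[
c(E)\le (C_0\log N_E+B_K)^4
\]
for every elliptic curve $E/K$ without complex multiplication. Under GRH, the exponent $4$ may be replaced by $1$.
\end{theorem}

We are able to dispense with GRH because of the quasi-Riemann hypothesis. This was proved for Dirichlet $L$-functions in \cite{OA26} and extended to all number fields by Cureton and Thorner \cite{CT26} and by Liu \cite{Li26}. These works are recent preprints, and they enter only through Theorem \ref{qrh} below. Any fixed zero-free half-plane would suffice for Theorem \ref{main}. As far as we know, that theorem was not previously available even under GRH.

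The main difficulty is the case in which $T_\ell(E)$ is reducible modulo a power of $\ell$. The method of Momose \cite{Mo95} and Larson and Vaintrob \cite{LV14a} evaluates the resulting character $\lambda$ on principal powers of prime ideals, and so gives bounds that are exponential in the class number. We evaluate $\lambda$ only on rational primes, as in the determinant argument of Faltings \cite{Fa83}; see also \cite{BD23}. This yields a congruence between monomials in the Frobenius eigenvalues of the conjugates of $E$, which may be a true identity and hence carry no information. We show that in this event some element of $G_\Q$ preserves the isogeny class of $E$ and interchanges the two diagonal characters. The primes with Frobenius in its coset then satisfy a second congruence, which is not an identity. In both cases a positive proportion of the small primes detect $\ell$, and averaging over them bounds the contributions of all $\ell$ at once.

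The paper is organized as follows. In \S\ref{groups}, we show that a subgroup of large index in $\GL_2(\Z_\ell)$ is nearly reducible. In \S\ref{cheb}, we combine the zero-free half-plane with the Faltings--Serre method. We prove the congruences in \S\ref{cong} and deduce Theorems \ref{main} and \ref{largest} in \S\ref{proofs}.

We stress that our results fall short of answering the uniformity question. \c{T}urca\c{s} \cite{Tu26} has deduced a positive answer, and a bound for $I(E)$ in terms of $d$ alone, from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu26} an announcement by Alp\"oge, unaccompanied by proofs, of that conjecture and of an explicit uniform bound for the non-surjective primes. If confirmed, these claims would be asymptotically stronger than our theorems. We make no use of them.

\section{Subgroups of \texorpdfstring{$\GL_2(\Z_\ell)$}{GL2(Zl)}}\label{groups}

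We first recall the classification of subgroups of $\GL_2(\F_\ell)$; see \cite[\S2]{Se72}.

\begin{proposition}\label{dickson}
Let $\ell\ge7$, and let $G\subseteq\GL_2(\F_\ell)$ be a subgroup not containing $\SL_2(\F_\ell)$. Then $G$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup, or else its image in $\PGL_2(\F_\ell)$ is $A_4$, $S_4$, or $A_5$. If $\ell\nmid\#G$, then its image in $\PGL_2(\F_\ell)$ has a cyclic subgroup of index at most $60$.
\end{proposition}

We need an $\ell$-adic counterpart. As in \cite{Lo15}, we obtain one by attaching a lattice in the Lie algebra to each open subgroup.

Let $v$ be the valuation on $\C_\ell$ with $v(\ell)=1$. For real $r>0$, we write $x\equiv y\pmod{\ell^r}$ if $v(x-y)\ge r$. A vector in a free module is \textit{primitive} if it belongs to a basis. Suppose that a profinite group $G$ acts continuously on $T\cong\Z_\ell^2$, and let $k\ge1$ be an integer. An \textit{eigencharacter of level $k$} is a character $\lambda\colon G\to(\O/\ell^k\O)^\times$, where $\O$ is the ring of integers of an extension of $\Q_\ell$ of degree at most $2$, such that
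\begin{enumerate}
\item there is a primitive $e\in T\otimes\O$ with $ge\equiv\lambda(g)e\pmod{\ell^k}$ for all $g\in G$, and
\item if $\O\ne\Z_\ell$, then $\lambda\bar\lambda\equiv\det\pmod{\ell^k}$, where the bar denotes conjugation over $\Q_\ell$.
\end{enumerate}
Setting $\lambda'\coloneqq\det/\lambda$, we have $\tr\equiv\lambda+\lambda'\pmod{\ell^k}$.

Let $U$ be $1+\ell\Mat_2(\Z_\ell)$ if $\ell$ is odd, and $1+8\Mat_2(\Z_2)$ if $\ell=2$. Let $\sll$ be the lattice of matrices of trace zero over $\Z_\ell$. For $g\in U$, put
\[
X(g)\coloneqq\log g-\tfrac12\tr(\log g)\in\sll ,
\]
so that $g$ is a scalar multiple of $\exp X(g)$. For an open subgroup $G\subseteq\GL_2(\Z_\ell)$, let $\mathfrak h(G)$ be the $\Z_\ell$-span of $X(G\cap U)$. It is a lattice stable under conjugation by $G$. Let $a(G)\ge1$ be the least integer $a$ with $\ell^a\sll\subseteq\mathfrak h(G)$. Finally, let $\Gamma(n)$ be the kernel of $\SL_2(\Z_\ell)\to\SL_2(\Z/\ell^n\Z)$.

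\begin{lemma}\label{contains}
The closed commutator subgroup of $G$ contains $\Gamma(4a(G)+3)$.
\end{lemma}
\begin{proof}
Put $a\coloneqq a(G)$ and $n\coloneqq2a+1\ge3$. Let $N\ge n$. An element of $\Gamma(N)$ is congruent modulo $\ell^{N+1}$ to $1+Y$ for some $Y\in\ell^N\sll$. Write $Y=\sum t_iX(g_i)$ with $g_i\in G\cap U$ and $t_i\in\ell^{N-a}\Z_\ell$. The product $\prod\exp(t_iX(g_i))$ lies in $\Z_\ell^\times G\cap\SL_2(\Z_\ell)$. It is congruent to $1+Y$ modulo $\ell^{2(N-a)}$, and so modulo $\ell^{N+1}$. Successive approximation now gives $\Gamma(n)\subseteq\Z_\ell^\times G$.

Next let $N\ge2n+1$ and $A,B\in\sll$. The commutator of $\exp(\ell^nA)$ and $\exp(\ell^{N-n-1}B)$ is a commutator of elements of $G$, and it is congruent to $1+\ell^{N-1}[A,B]$ modulo $\ell^{N+1}$. The brackets $[A,B]$ span a lattice containing $\ell\sll$. Hence every element of $\Gamma(N)$ is congruent modulo $\ell^{N+1}$ to a product of commutators, and we conclude by successive approximation again.
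\end{proof}

\begin{lemma}\label{eigen}
Let $G\subseteq\GL_2(\Z_\ell)$ be open. Suppose that $\ell\le5$, or that the reduction of $G$ does not contain $\SL_2(\F_\ell)$. Then some open subgroup of $G$ of index at most $1536$ has an eigencharacter of level $k\ge a(G)/30$.
\end{lemma}
\begin{proof}
If $a(G)<15$, we take $k=1$. For $\ell\le5$, we use the kernel of reduction. For $\ell\ge7$, Proposition \ref{dickson} gives a subgroup of index at most $60$ whose reduction lies in a Borel or Cartan subgroup.

Assume that $a(G)\ge15$, and put $k\coloneqq\lfloor a(G)/15\rfloor$. We begin with an observation. Suppose that $X\in\sll$, and that every element $g$ of a subgroup $G'$ is congruent modulo $\ell^k$ to some $g^*\in\Q_\ell[X]$. Then $G'$ has an eigencharacter of level $k$. Indeed, let $\O$ be the ring of integers of $\Q_\ell(\sqrt{-\det X})$, and let $e\in\O^2$ be a primitive eigenvector of $X$. It is an eigenvector of each $g^*$, and if $\O\ne\Z_\ell$, then the eigenvalue has norm $\det g^*$.

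Choose a basis $X_1,X_2,X_3$ of $\sll$ such that $\mathfrak h(G)$ has basis $\ell^{a_i}X_i$, where $a_1\le a_2\le a_3=a(G)$. One of $a_1$, $a_2-a_1$, and $a_3-a_2$ is at least $5k$.

Suppose that $a_1\ge5k$, so that $G\cap U$ is scalar modulo $\ell^{5k}$. For $\ell\le5$, we take the subgroup $G\cap U$, whose index is at most $\#\GL_2(\Z/8\Z)=1536$. Let $\ell\ge7$. If $g=1+Y\in G$ had order $\ell$ modulo $\ell$, then $g^\ell\equiv1+\ell Y\pmod{\ell^2}$ would lie in $U$ without being scalar modulo $\ell^2$. Thus the reduction of $G$ has order prime to $\ell$, and some subgroup $G'$ of index at most $60$ has cyclic image in $\PGL_2(\F_\ell)$. Let $g_0\in G'$ map to a generator. If $g\in G$ is scalar modulo $\ell$, then it is a scalar times an $\ell$-adic power of $g^{\ell-1}\in G\cap U$, and so is scalar modulo $\ell^k$. Hence $G'$ lies in $\Z_\ell[g_0]$ modulo $\ell^k$, and the observation applies.

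In the other two cases, we claim that there are a primitive $X\in\sll$ and units $c(g)$ with
\begin{equation}\label{line}
gXg^{-1}\equiv c(g)X\pmod{\ell^{5k-1}}\qquad\text{for all }g\in G.
\end{equation}
If $a_2-a_1\ge5k$, take $X=X_1$. If $a_3-a_2\ge5k$, then $G$ preserves the span of $X_1$ and $X_2$ modulo $\ell^{5k}$, and hence that of $[X_1,X_2]$. The bracket $\bigwedge^2\sll\to\sll$ is injective and its image contains $2\sll$, so one of $[X_1,X_2]$ and $\frac12[X_1,X_2]$ is primitive. This proves the claim.

If $v(\det X)\ge k$, then the kernel of $X$ modulo $\ell^k$ is spanned by a primitive vector and is stable under $G$, so we are done. Otherwise, taking determinants in \eqref{line} gives $c(g)^2\equiv1\pmod{\ell^{4k}}$, whence $c(g)\equiv\pm1\pmod{\ell^{4k-1}}$. So a subgroup $G'$ of index at most $2$ commutes with $X$ modulo $\ell^{4k-1}$. For $g\in G'$, the same property of the bracket shows that $2g-\tr g$ is a multiple of $X$ modulo $\ell^{4k-2}$. Thus $g$ lies in $\Q_\ell[X]$ modulo $\ell^{4k-3}$, and the observation applies once more.
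\end{proof}

\section{The effective Chebotarev density theorem}\label{cheb}

Our analytic input is the following theorem.

\begin{theorem}\label{qrh}
No Hecke $L$-function of a finite order character of a number field has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}
\begin{proof}
See \cite[Main theorem]{Li26}, which builds on \cite{OA26} and \cite{CT26}.
\end{proof}

Put $\theta\coloneqq7/8$, or $\theta\coloneqq1/2$ if GRH is assumed, and let $\gamma\coloneqq1/(1-\theta)$. Thus $\gamma$ is $8$ or $2$. Define $w(u)\coloneqq u\log(1/u)$ for $0<u\le1$, and $w(u)\coloneqq0$ for $u>1$. The next statement is a smoothed form of the theorem of Lagarias and Odlyzko \cite{LO77}. See \cite{FSW26} for another version of that theorem under the quasi-Riemann hypothesis.

\begin{lemma}\label{cdt}
Let $M/F$ be a Galois extension of number fields with group $G$, unramified outside an ideal $\mathfrak m$, and let $\mathcal C\subseteq G$ be a conjugacy class. For $x\ge1$, we have
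\[
\sum_{\mathfrak p}w(N\mathfrak p/x)\log N\mathfrak p=\frac{\#\mathcal C}{\#G}\cdot\frac x4+O\bigl(x^\theta(\log d_M+[M:\Q]+\log N\mathfrak m)\bigr),
\]
where $\mathfrak p$ runs over the primes of $F$ of residue degree one with $\mathfrak p\nmid\mathfrak m$ and Frobenius class $\mathcal C$. The implied constant is absolute and effective.
\end{lemma}
\begin{proof}
Fix $g\in\mathcal C$, put $H\coloneqq\langle g\rangle$, and let $n_H\coloneqq[M^H:\Q]$. The indicator function of $\mathcal C$ is
\[
\frac{\#\mathcal C}{\#G}\sum_{\psi}\overline{\psi(g)}\,\Ind_H^G\psi ,
\]
where $\psi$ runs over the characters of $H$. View $\psi$ as a primitive Hecke character of $M^H$, and let $A_\psi$ be $d_{M^H}$ times the norm of its conductor. In the identity
\[
\sum_{\mathfrak q}\sum_{j\ge1}\psi(\mathfrak q)^j\,w(N\mathfrak q^j/x)\log N\mathfrak q=-\frac1{2\pi i}\int_{(2)}\frac{L'}{L}(s,\psi)\frac{x^s\,ds}{(s+1)^2},
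\]
move the contour to $\operatorname{Re}s=-1/2$. Both $(L'/L)(-\frac12+it,\psi)$ and the number of nontrivial zeros with ordinate in $[t,t+1]$ are $O(\log A_\psi+n_H\log(|t|+2))$; see \cite[\S\S5--6]{LO77}. The zero at $s=0$ has order at most $n_H$. Hence the sum is $O(x^\theta(\log A_\psi+n_H))$, apart from a main term $x/4$ when $\psi$ is trivial. Moreover, $\sum_\psi(\log A_\psi+n_H)=\log d_M+[M:\Q]$.

By the induction property of Artin $L$-functions, this proves the asserted estimate for a sum over all prime powers of $F$. In that sum, the coefficient of $\mathfrak p^j$ is the average of the indicator function of $\mathcal C$ over a coset of inertia, so it lies in $[0,1]$. The terms whose norm is not a prime contribute $O([F:\Q]\sqrt x)$. The other terms with $\mathfrak p\mid\mathfrak m$ contribute $O(\log N\mathfrak m)$.
\end{proof}

We shall use Lemma \ref{cdt} through the following proposition. Its first step is the technique of Faltings and Serre that underlies \cite{MW21}, applied to polynomials instead of traces.

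\begin{proposition}\label{fs}
For each $n\ge1$ there is an effectively computable $C_1(n)$ with the following property. Let $F$ be a number field and $\mathfrak m$ a nonzero ideal. Let $\rho$ be a continuous matrix representation of $G_F$ over $\Z_2$, and let $L/F$ be a Galois extension. Assume that both have degree at most $n$ and are unramified outside $\mathfrak m$. Let $\sigma\in G_F$, and let $f$ be a polynomial over $\Q_2$ of degree at most $n$ in the matrix entries, such that $f\circ\rho$ does not vanish identically on $\sigma G_L$.

Let $\mathcal P$ be the set of primes $\mathfrak p\nmid\mathfrak m$ of residue degree one that have a Frobenius element $\varphi\in\sigma G_L$ with $f(\rho(\varphi))\ne0$. Then
\[
\sum_{\mathfrak p\in\mathcal P}w(N\mathfrak p/x)\log N\mathfrak p\ge\frac{x}{C_1(n)}
\quad\text{for all }x\ge C_1(n)\bigl(\log d_F+[F:\Q]+\log N\mathfrak m\bigr)^\gamma .
\]
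\end{proposition}
\begin{proof}
Let $\tilde\rho$ be the direct sum of $\rho$ and the regular representation of $\Gal(L/F)$. Let $W$ be the module of functions $G_F\to\Z_2$ that are given by polynomials over $\Q_2$ of degree at most $n+1$ in the entries of $\tilde\rho$. It is the unit ball of a finite-dimensional normed space, so it is free of rank bounded in terms of $n$. The group $G_F$ acts on $W$ by right translation. The kernel of its action on $W/2W$ cuts out a Galois extension $M/F$ that is unramified outside $\mathfrak m$ and whose degree $m$ is bounded in terms of $n$.

The indicator function of $\sigma G_L$ is an entry of $\tilde\rho$. Multiplying it by $f\circ\rho$ and by a suitable power of $2$, we obtain a function $f_0\in W$ that takes a unit value at some $g_0$. For $h\in G_M$, we have $f_0(g_0h)\equiv f_0(g_0)\pmod2$. Hence $\mathcal P$ contains every prime counted in Lemma \ref{cdt} for the class of $g_0$ in $\Gal(M/F)$.

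At a prime $\mathfrak P$ of $M$ with ramification index $e$ over $F$, the different of $M/F$ has valuation at most $e-1+v_{\mathfrak P}(e)$. So the different divides $m\mathfrak m$, and
\[
\log d_M\le m\bigl(\log d_F+[F:\Q]\log m+\log N\mathfrak m\bigr).
\]
The proposition now follows from Lemma \ref{cdt}.
\end{proof}

\section{Congruences between Frobenius eigenvalues}\label{cong}

In this section, we turn an eigencharacter into a congruence that holds at many small primes. We fix an embedding $\overline\Q\to\C_\ell$ and write $\chi$ for the $\ell$-adic cyclotomic character. All constants are effectively computable.

\subsection{Approximate periods}

We need two local lemmas whose constants do not depend on $\ell$. They are finite-level versions of results of Tate \cite{Ta67}.

\begin{lemma}\label{period}
Let $F/\Q_\ell$ be a finite extension, and let $E/F$ be a semistable elliptic curve. Let $\lambda$ be an eigencharacter of level $k$ for $G_F$ acting on $T\coloneqq T_\ell(E)$, with $\O\subseteq F$. Then there are $\epsilon\in\{0,1\}$ and $x\in\C_\ell^\times$ such that
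\[
\lambda(g)\equiv\chi(g)^\epsilon\,g(x)/x\pmod{\ell^{k/2}}\qquad\text{for all }g\in G_F.
\]
\end{lemma}
\begin{proof}
By the Hodge--Tate decomposition, there is a nonzero $u_0\in T\otimes\C_\ell$ with $gu_0=\chi(g)u_0$ for the semilinear action. Choose $y$ so that $u\coloneqq yu_0$ is primitive in $T\otimes\O_{\C_\ell}$. Complete it to a basis $u,u'$ such that $u\wedge u'$ is a generator of $\bigwedge^2T$. Since $\det T=\chi$, we have
\[
gu=\chi(g)\frac{g(y)}{y}\,u\qquad\text{and}\qquad gu'\in\frac{y}{g(y)}\,u'+\O_{\C_\ell}u .
\]
Write the vector $e$ attached to $\lambda$ as $su+s'u'$. Comparing coefficients of $u'$ gives $g(s')y/g(y)\equiv\lambda(g)s'\pmod{\ell^k}$. If $v(s')\le k/2$, we may therefore take $\epsilon=0$ and $x=s'/y$. Otherwise $s$ is a unit and $e\equiv su\pmod{\ell^{k/2}}$, so we may take $\epsilon=1$ and $x=sy$.
\end{proof}

\begin{lemma}\label{tate}
For each $D\ge1$ there is a constant $c$ with the following property. Let $[F:\Q_\ell]\le D$ and $r>c$. Let $\eta$ be a character of $G_F$ with values in $\O_F^\times$ modulo $\ell^r$ that factors through $\Gal(F(\mu_{\ell^\infty})/F)$. Suppose that for some $x\in\C_\ell^\times$, we have $\eta(g)\equiv g(x)/x\pmod{\ell^r}$ for all $g$. Then $\eta^m\equiv1\pmod{\ell^{r-c}}$ for some positive integer $m\le\ell^c$.
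\end{lemma}
\begin{proof}
Put $F_n\coloneqq F(\mu_{\ell^n})$, and let $t\colon F_n\to F$ be the trace divided by $[F_n:F]$. The different of $\Q_\ell(\mu_{\ell^n})/\Q_\ell$ has valuation at least $n-1$, and that of $F/\Q_\ell$ has valuation at most $D$. So the different of $F_n/F$ has valuation at least $n-1-D$, while $v([F_n:F])\le n-1$. It follows that
\begin{equation}\label{trace}
v(t(y))\ge v(y)-b\quad\text{for all }y\in F_n,\qquad\text{where }b\coloneqq D+2.
\end{equation}

There is an integer $m\le\ell^{D(b+3)}$ such that $u^m\equiv1\pmod{\ell^{b+3}}$ for all $u\in\O_F^\times$. Take $c\coloneqq D(b+3)$, and replace $\eta$ and $x$ by their $m$-th powers. We use the theorem of Ax \cite{Ax70}: if $H\subseteq G_F$ is closed and $v(gx-x)\ge s$ for all $g\in H$, then $v(x-y)\ge s-2$ for some algebraic $y$ fixed by $H$.

Applying this with $H=G_F$ and dividing $x$ by an element of $F$, we may assume that $x\equiv1\pmod{\ell^{b+1}}$. Applying it with $H=G_{F(\mu_{\ell^\infty})}$, we find $n\ge1$ and $y\in F_n$ with $y\equiv x\pmod{\ell^{r-2}}$. Then $y\equiv1\pmod{\ell^{b+1}}$, so $t(y)$ is a unit by \eqref{trace}. Also $g(y)\equiv\eta(g)y\pmod{\ell^{r-2}}$. Since $t$ is $F$-linear and $t(g(y))=t(y)$, we obtain $\eta(g)\equiv1\pmod{\ell^{r-2-b}}$.
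\end{proof}

\subsection{The transfer of an eigencharacter}

Let $M$ be a number field, and let $\psi$ be a character of $G_M$ with values in $\O^\times$ modulo $\ell^r$. The \textit{transfer} $\Psi$ of $\psi$ is its composite with the transfer map $G_\Q^{\mathrm{ab}}\to G_M^{\mathrm{ab}}$. Let $L$ be the Galois closure of $M/\Q$. For $\sigma\in G_\Q$ and $h\in G_L$, put $\psi^\sigma(h)\coloneqq\psi(\sigma^{-1}h\sigma)$. Then
\begin{equation}\label{transfer}
\Psi(h)=\prod_{\sigma\in G_\Q/G_M}\psi^\sigma(h)\qquad\text{for all }h\in G_L.
\end{equation}

In class field theory, the transfer corresponds to the inclusion of the id\`eles of $\Q$ in those of $M$. Suppose that $\psi$ is unramified at the finite places not above $\ell$. Then $\Psi$ factors through $\Gal(\Q(\mu_{\ell^\infty})/\Q)=\Z_\ell^\times$. If in addition $\psi=\chi^{b_{\mathfrak l}}$ on the inertia group at each $\mathfrak l\mid\ell$, then
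\begin{equation}\label{local}
\Psi=\chi^{b},\qquad\text{where }b=\sum_{\mathfrak l\mid\ell}b_{\mathfrak l}\,[M_{\mathfrak l}:\Q_\ell].
\end{equation}

\begin{proposition}\label{cyc}
For each $D\ge1$ there are constants $B_0$ and $\delta_0>0$ with the following property. Let $M$ be a number field of degree $n\le D$, and let $E/M$ be a semistable elliptic curve. Let $\lambda$ be an eigencharacter of level $k$ for $G_M$ acting on $T_\ell(E)$, and let $\Lambda$ be its transfer. Then
\[
\Lambda^B\equiv\chi^b\pmod{\ell^r}
\]
for some integers $1\le B\le B_0$ and $0\le b\le Bn$, and some real number $r$ with $\delta_0k\le r\le k/2$.
\end{proposition}
\begin{proof}
An inertia element $g$ at a prime not above $\ell$ satisfies $(g-1)^2=0$ on $T_\ell(E)$. Hence $\lambda$ is unramified at such primes modulo $\ell^{k/2}$, and $\Lambda$ factors through $\Z_\ell^\times$ modulo $\ell^{k/2}$.

If $\O\ne\Z_\ell$, then $\Lambda\bar\Lambda\equiv\chi^n$. In that case it is enough to show that $\Lambda$ takes values in $\Z_\ell$ modulo $\ell^r$, for then $\Lambda^2\equiv\chi^n$. Let $k_0\ge2$ be sufficiently large in terms of $D$. We distinguish three cases.

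\smallskip
\textit{Case 1: $k<k_0$.} We work modulo the maximal ideal of $\O$, which allows $r=1/2$. Here $\Lambda$ is a character of $\Z_\ell^\times$ of order prime to $\ell$, so it takes values in $\F_\ell$. This settles the case $\O\ne\Z_\ell$.

Let $\O=\Z_\ell$, and let $\mathfrak l\mid\ell$ have ramification index $e$. On inertia at $\mathfrak l$, we have $\lambda^e\equiv\chi^j\pmod\ell$ for some $0\le j\le e$. For good reduction, this follows from the classification of group schemes of order $\ell$ \cite[\S3.4]{Ra74}. For multiplicative reduction, it follows from Tate's uniformization. We now apply \eqref{local} to $\lambda^B$ with $B=n!$.

\smallskip
\textit{Case 2: $k\ge k_0$, $\ell>D+3$, and $\O=\Z_\ell$.} The curve $E$ has a rational cyclic subgroup of order $\ell^2$. Dividing by its subgroup of order $\ell$ gives a curve $E'$ such that $E'[\ell]$ is the direct sum of two rational subgroups of order $\ell$.

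Suppose that $E$, and hence $E'$, has supersingular reduction at some $\mathfrak l\mid\ell$. The ramification index is less than $\ell-1$, so finite flat models are unique \cite[Th\'eor\`eme 3.3.3]{Ra74}. Thus the special fiber of $E'[\ell]$ is a product of two connected group schemes of order $\ell$. This is impossible, because its tangent space has dimension one.

The reduction at each $\mathfrak l\mid\ell$ is therefore ordinary or multiplicative. So inertia at $\mathfrak l$ acts through $\chi$ on a line in $T_\ell(E)$ and trivially on the quotient. For inertia elements $g$ and $g'$, we deduce that
\[
(\lambda(g)-\chi(g))(\lambda(g')-1)\equiv0\pmod{\ell^k}.
\]
Hence $\lambda$ is congruent to $\chi$ or to $1$ modulo $\ell^{k/2}$ on the whole inertia group. We apply \eqref{local} with $B=1$.

\smallskip
\textit{Case 3: $k\ge k_0$, and either $\ell\le D+3$ or $\O\ne\Z_\ell$.} Let $F\subseteq\C_\ell$ be the field generated by $\O$ and the Galois closure of $M$. Then $[F:\Q_\ell]\le2\cdot D!$. Each $\lambda^\sigma$ is an eigencharacter for the conjugate curve $E^\sigma$. By Lemma \ref{period} and \eqref{transfer}, there are an integer $0\le j\le n$ and $x\in\C_\ell^\times$ such that $\eta\coloneqq\Lambda\chi^{-j}$ satisfies
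\[
\eta(g)\equiv g(x)/x\pmod{\ell^{k/2}}\qquad\text{for all }g\in G_F.
\]
The image of $G_F$ in $\Z_\ell^\times$ has index at most $[F:\Q_\ell]$. So Lemma \ref{tate} gives a constant $c'$, depending only on $D$, and a positive integer $m\le\ell^{c'}$ such that $\eta^m\equiv1\pmod{\ell^{k/2-c'}}$ on $G_\Q$. We take $k_0\ge8c'$. If $\ell\le D+3$, then we are done, with $B=m$ and $r=k/4$.

Otherwise $\ell\ge5$ and $\O\ne\Z_\ell$. Write $\eta=\zeta u$, where $\zeta$ has order prime to $\ell$ and $u$ takes values in the principal units. Principal units $z$ of $\O$ satisfy $v(z-1)\ge1/2>1/(\ell-1)$, and hence $v(z^m-1)=v(z-1)+v(m)$. Thus $u\equiv1\pmod{\ell^{k/2-2c'}}$. Moreover, $\zeta$ is a character of $\Z_\ell^\times$ of order prime to $\ell$, so it takes values in $\Z_\ell$. Therefore $\Lambda$ takes values in $\Z_\ell$ modulo $\ell^{k/4}$, as required.
\end{proof}

\subsection{The congruences}\label{congsub}

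Let $K$ be a number field of degree $d$, and let $E/K$ be an elliptic curve without complex multiplication such that $E[12]\subseteq E(K)$. Then $E$ is semistable. Put
\[
Q\coloneqq2+\log\rad(d_KN_E)\qquad\text{and}\qquad D\coloneqq1536d,
\]
and let $B_0$ be the constant that Proposition \ref{cyc} attaches to $D$.

For a prime $p\nmid d_KN_E$, consider the $2d$ eigenvalues of Frobenius at $p$ on the Weil restriction of $E$ to $\Q$. Form all monomials in them of degree at most $\max(2B_0D,D!)$. Let $A(p)$ be the absolute value of the product of the nonzero differences of ordered pairs of these monomials. The factors are algebraic integers, and they are permuted by $G_\Q$. So $A(p)$ is a positive integer, and $v(A(p))$ is at least the valuation of any one factor. The eigenvalues have absolute value $\sqrt p$, whence
\begin{equation}\label{size}
\log A(p)\ll_d\log p.
\end{equation}
It is essential that $A(p)$ does not depend on $\ell$.

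\begin{theorem}\label{key}
There are positive constants $C_2$ and $\delta$, depending only on $d$, with the following property. Let $K\subseteq M\subseteq K(E[\ell^\infty])$ with $[M:K]\le1536$. Suppose that $G_M$ has an eigencharacter $\lambda$ of level $k$ on $T_\ell(E)$. Then
\[
\sum_{\substack{p\nmid d_KN_E\\ v(A(p))\ge\delta k}}w(p/x)\log p\ge\delta x\qquad\text{for all }x\ge C_2(Q+\log\ell)^\gamma .
\]
\end{theorem}
\begin{proof}
Put $n\coloneqq[M:\Q]$, and let $B$, $b$, and $r$ be as in Proposition \ref{cyc}. Let $L$ be the Galois closure of $M$, and put $t\coloneqq[L:\Q]\le D!$. We shall apply Proposition \ref{fs} with
\[
F=\Q,\qquad\mathfrak m=\rad(2\ell d_KN_E),\qquad\rho=\Ind_{G_K}^{G_\Q}T_2(E),
\]
the field $L$, and polynomials of degree bounded in terms of $d$. On $G_L$, the representation $\rho$ is block diagonal, and its blocks are the Tate modules of the conjugates of $E$. It is enough to find one set $\mathcal P$ as in that proposition such that
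\begin{equation}\label{goal}
v(A(p))\ge r/2\qquad\text{for all }p\in\mathcal P.
\end{equation}

Every isogeny between conjugates of $E$ is defined over $L$. Indeed, $G_L$ acts by a sign on a generator of the group of homomorphisms. The sign is trivial because the generator is nonzero on the $3$-torsion, which is rational over $L$. Let $E_1=E,E_2,\dots,E_s$ represent the isogeny classes of the conjugates. Let $n_i$ be the number of $\sigma\in G_\Q/G_M$ such that $E^\sigma$ is isogenous to $E_i$.

\smallskip
\textit{Step 1: the trivial coset.} For $h\in G_L$, let $\alpha_i$ and $\beta_i$ be the eigenvalues of $h$ on $T_2(E_i)$, and put
\[
f_1\coloneqq\prod_{\mathbf m}\Bigl(\prod_{i}\alpha_i^{B(n+m_i)}\beta_i^{B(n-m_i)}-\prod_i(\alpha_i\beta_i)^{Bn}\Bigr),
\]
where $\mathbf m$ runs over the nonzero integer vectors in $[-n,n]^s$. This expression is symmetric in each pair $\alpha_i,\beta_i$, so it is a polynomial in the entries of $\rho(h)$. By the theorems of Serre \cite{Se72} and Faltings \cite{Fa83}, together with Goursat's lemma, the Zariski closure of the image of $G_L$ on $\bigoplus_iT_2(E_i)$ contains $\SL_2^s$. Hence $f_1$ does not vanish identically on $G_L$. Let $\mathcal P_1$ be the set of primes that Proposition \ref{fs} attaches to $f_1$ and the trivial coset.

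If \eqref{goal} holds for $\mathcal P_1$, then we are done. So assume that $v(A(p))<r/2$ for some $p\in\mathcal P_1$, and let $\varphi\in G_L$ be the corresponding Frobenius element. From now on, $\alpha_i,\beta_i\in\overline\Q$ denote its eigenvalues on $E_i$. They satisfy $\alpha_i\beta_i=p$, and
\begin{equation}\label{generic}
\prod_i(\alpha_i/\beta_i)^{Bm_i}\ne1\qquad\text{for all nonzero integer vectors }\mathbf m\in[-n,n]^s.
\end{equation}
In particular $\alpha_1\ne\beta_1$, and so $v(\alpha_1-\beta_1)\le v(A(p))<r/2$.

If $E^\sigma$ is isogenous to $E_i$, then $(\lambda^\sigma(\varphi)-\alpha_i)(\lambda^\sigma(\varphi)-\beta_i)\equiv0\pmod{\ell^k}$. As $r\le k/2$, we can assign to each such $\sigma$ one of $\alpha_i$ and $\beta_i$ that is congruent to $\lambda^\sigma(\varphi)$ modulo $\ell^r$. We label the eigenvalues so that $\alpha_1$ is assigned to the identity. Suppose that $\alpha_i$ is assigned $j_i$ times. By \eqref{transfer} and Proposition \ref{cyc},
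\[
\prod_i\alpha_i^{Bj_i}\beta_i^{B(n_i-j_i)}\equiv p^b=(\alpha_1\beta_1)^b\pmod{\ell^r}.
\]
Both sides are among the monomials that define $A(p)$. Since $v(A(p))<r$, they are equal. Comparing absolute values gives $2b=Bn$. Squaring and dividing by $p^{Bn}$, we find that
\[
\prod_i(\alpha_i/\beta_i)^{B(2j_i-n_i)}=1.
\]
By \eqref{generic}, this forces $j_1=n_1/2$. Hence there is $\sigma\in G_\Q$ such that $E^\sigma$ is isogenous to $E$ and
\begin{equation}\label{opposite}
\lambda(\varphi)\equiv\alpha_1\quad\text{and}\quad\lambda^\sigma(\varphi)\equiv\beta_1\pmod{\ell^r}.
\end{equation}

\smallskip
\textit{Step 2: the element $\sigma$ interchanges $\lambda$ and $\lambda'$.} Write $\tau\coloneqq\tr\rho_{E,\ell}$. Since $E^\sigma$ and $E$ are isogenous over $L$, we have $\tau\equiv\lambda+\lambda'\equiv\lambda^\sigma+\lambda'^\sigma\pmod{\ell^k}$ on $G_L$. Thus \eqref{opposite} gives $\lambda'(\varphi)\equiv\beta_1$ and $\lambda'^\sigma(\varphi)\equiv\alpha_1$ modulo $\ell^r$. For $h\in G_L$, the two expressions for $\tau$ now yield
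\[
(\alpha_1-\beta_1)\lambda(h)\equiv\tau(\varphi h)-\beta_1\tau(h)\equiv(\alpha_1-\beta_1)\lambda'^\sigma(h)\pmod{\ell^r}.
\]
Therefore $\lambda\equiv\lambda'^\sigma\pmod{\ell^{r/2}}$ on $G_L$.

Let $g\in\sigma G_L$. Then $g^t\in G_L$, and $\lambda'^\sigma(g^t)=\lambda'(g^{-1}g^tg)=\lambda'(g^t)$. It follows that
\begin{equation}\label{disc}
\tau(g^t)^2-4\chi(g^t)\equiv\bigl(\lambda(g^t)-\lambda'(g^t)\bigr)^2\equiv0\pmod{\ell^r}.
\end{equation}

\smallskip
\textit{Step 3: the coset of $\sigma$.} Let $f_2$ be the discriminant of the characteristic polynomial of the block of $\rho(g)^t$ that belongs to $T_2(E)$. We claim that $f_2$ does not vanish identically on $\sigma G_L$.

Composing $\sigma\colon T_2(E)\to T_2(E^\sigma)$ with an isogeny $E^\sigma\to E$ gives $J\in\GL_2(\Q_2)$ such that
\[
\rho_{E,2}(\sigma h\sigma^{-1})=J\rho_{E,2}(h)J^{-1}\qquad\text{for all }h\in G_L.
\]
For $g=\sigma h$, the matrices $\rho_{E,2}(g^t)$ and $(J\rho_{E,2}(h))^t$ therefore act in the same way by conjugation on $\rho_{E,2}(G_L)$. That group is open in $\GL_2(\Z_2)$, so the two matrices differ by a scalar. By openness again, we can choose $h$ so that $(J\rho_{E,2}(h))^t$ has distinct eigenvalues. This proves the claim.

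Let $\mathcal P_2$ be the set of primes attached to $f_2$ and the coset $\sigma G_L$. Let $p'\in\mathcal P_2$, with corresponding Frobenius element $g$. Then $g^t$ is a power of a Frobenius element of $G_L$, so it has the same characteristic polynomial on $T_2(E)$ and on $T_\ell(E)$. The two roots are distinct, and they are $t$-th powers of Frobenius eigenvalues of the Weil restriction. Their difference is thus a factor of $A(p')$, and it has valuation at least $r/2$ by \eqref{disc}. So \eqref{goal} holds for $\mathcal P_2$.
\end{proof}

\section{Bounds on the index and on the largest non-surjective prime}\label{proofs}

\subsection{Completing the proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $K$ by $K(E[12])$ multiplies $d$ by at most $4608$ and $\rad(d_KN_E)$ by at most $6$, and it does not decrease the index. So we may assume that we are in the setting of \S\ref{congsub}. As $Q\ge2$, it suffices to prove that $\log I(E)\ll_d\log Q$.

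Put $G\coloneqq\rho_E(G_K)$ and $G_\ell\coloneqq\rho_{E,\ell}(G_K)$. Let $S$ be the finite set consisting of $2$, $3$, $5$, and the primes $\ell$ for which the image of $\bar\rho_{E,\ell}$ does not contain $\SL_2(\F_\ell)$. By Lemma \ref{eigen}, Theorem \ref{key} applies to each $\ell\in S$ with some level $k_\ell\ge a(G_\ell)/30$.

In particular, each $\ell\in S$ divides $A(p)$ for some $p\le C_2(Q+\log\ell)^\gamma$. By \eqref{size}, we get $\log\ell\ll_d\log(Q+\log\ell)$, and hence $\log\ell\ll_dQ$. Thus there is a single $x$ with $2\le x\ll_dQ^\gamma$ that is admissible in Theorem \ref{key} for all $\ell\in S$. Summing over $\ell$, we obtain
\[
\delta^2x\sum_{\ell\in S}k_\ell\log\ell\le\sum_{p\nmid d_KN_E}w(p/x)(\log p)\log A(p)\ll_dx\log x .
\]
Consequently,
\begin{equation}\label{sum}
\sum_{\ell\in S}a(G_\ell)\log\ell\ll_d\log Q.
\end{equation}

It remains to pass from the groups $G_\ell$ to $G$. First let $\ell\notin S$. The simple group $\operatorname{PSL}_2(\F_\ell)$ is a composition factor of $G$, but it is not a subquotient of $\GL_2(\Z_{\ell'})$ for any $\ell'\ne\ell$. So it is a composition factor of the intersection of $G$ with the direct factor $\GL_2(\Z_\ell)$. By Serre's lifting lemma, this intersection contains $\SL_2(\Z_\ell)$; see \cite[IV.3.4]{Se68}. Therefore
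\begin{equation}\label{outside}
G\supseteq\prod_{\ell\notin S}\SL_2(\Z_\ell).
\end{equation}

Next put $m\coloneqq4\prod_{\ell\in S}\ell$ and $N\coloneqq\#\GL_2(\Z/m\Z)\le m^4$. Let $H$ be the kernel of $G\to\GL_2(\Z/m\Z)$, and let $H_\ell$ be its image in $G_\ell$. For $\ell\in S$, the group $H_\ell$ is pro-$\ell$, so $H$ surjects onto $\prod_{\ell\in S}H_\ell$. For $g\in G_\ell\cap U$, we have $g^N\in H_\ell$ and $X(g^N)=NX(g)$. Hence $a(H_\ell)\le a(G_\ell)+v_\ell(N)$, where $v_\ell$ is the $\ell$-adic valuation.

The closed commutator subgroup of $H$ lies in $\SL_2(\widehat\Z)$. By Lemma \ref{contains}, its projection to the primes in $S$ contains the product of the groups $\Gamma(4a(H_\ell)+3)$. Together with \eqref{outside}, this shows that
\[
[\SL_2(\widehat\Z):G\cap\SL_2(\widehat\Z)]\le\prod_{\ell\in S}\ell^{12a(H_\ell)+9}\le m^{57}\prod_{\ell\in S}\ell^{12a(G_\ell)}.
\]
Since $a(G_\ell)\ge1$, the logarithm of the right-hand side is $O_d(\log Q)$ by \eqref{sum}. Finally, $\det\rho_E$ is the cyclotomic character, so $\det G$ has index at most $d$ in $\widehat\Z^\times$.
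\end{proof}

\subsection{The largest non-surjective prime}

When $K$ is fixed, we can afford the class number, and we use the following result in place of \S\ref{cong}. Let $\bar\chi$ be the mod $\ell$ cyclotomic character.

\begin{theorem}\label{lv}
For each number field $K$ there is an effectively computable finite set of primes $S_K$ with the following property. Let $E/K$ be an elliptic curve, let $\ell\notin S_K$, and let $\psi$ be a one-dimensional constituent of $E[\ell]\otimes\overline{\F}_\ell$. Then either
\begin{enumerate}
\item $\psi^{12}=\psi_0^{12}$, where $\psi_0$ is a constituent of $E_0[\ell]\otimes\overline{\F}_\ell$ for an elliptic curve $E_0/K$ with complex multiplication by a subfield of $K$, or
\item $\psi^{12}=\bar\chi^6$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorem 1]{LV14a}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{largest}]
Let $\ell$ be a non-surjective prime. We may assume that $\ell$ exceeds any effective constant depending on $K$. In particular, we assume that $\ell\ge7$, that $\ell\notin S_K$, and that $\ell\nmid d_K$. Then $\det\bar\rho_{E,\ell}$ is surjective, so the image of $\bar\rho_{E,\ell}$ does not contain $\SL_2(\F_\ell)$. Fix one elliptic curve over $K$ for each of the finitely many CM $j$-invariants in $K$.

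We claim that there are a Galois extension $L/K$ of degree at most $60$ and an element $\sigma\in G_K$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $L\subseteq K(E[\ell])$, and $\tr\bar\rho_{E,\ell}=0$ on $\sigma G_L$;
\item[(b)] $\sigma=1$, and for one of the fixed curves $E_0$, we have $L\subseteq K(E[\ell],E_0[\ell])$ and $\tr\bar\rho_{E,\ell}=\tr\bar\rho_{E_0,\ell}$ on $G_L$.
\end{enumerate}

A matrix of order $2$ in $\PGL_2(\F_\ell)$ has trace zero. So (a) holds if the projective image is $A_4$, $S_4$, or $A_5$. It also holds if the image lies in the normalizer of a Cartan subgroup but not in the Cartan subgroup itself. By Proposition \ref{dickson}, we may therefore assume that $E[\ell]\otimes\overline{\F}_\ell$ has constituents $\psi$ and $\bar\chi/\psi$, and we apply Theorem \ref{lv}.

In case (1), twisting $E_0$ does not change $\psi_0^{12}$, so we may take $E_0$ to be one of the fixed curves. Then (b) holds for the field cut out by $\psi/\psi_0$.

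In case (2), the ratio $\eta\coloneqq\psi^2/\bar\chi$ of the two constituents satisfies $\eta^6=1$. If $\eta$ takes the value $-1$, then (a) holds for the field cut out by $\eta$. Otherwise $\eta^3=1$, and we show that $\ell$ is bounded in terms of $K$. Fix a prime $\mathfrak q$ of $K$ whose norm is a prime $q\ge5$, and assume that $\ell>q^3$. If $E$ has potentially multiplicative reduction at $\mathfrak q$, then $\eta$ takes the value $q^{\pm1}$, so $\ell\mid q^3-1$, a contradiction. If not, then $E$ acquires good reduction over a totally ramified extension of $K_{\mathfrak q}$. The trace of Frobenius $a$ then satisfies $a^2\le4q$, and $\eta^3=1$ implies that $a^2$ is congruent to $q$ or $4q$ modulo $\ell$. As $q$ is not a square, we get $\ell\le4q$, which is again a contradiction. This proves the claim.

Now apply Proposition \ref{fs} with $F=K$ and $n=60$. We take $\tr\rho_{E,2}$ as the function $f\circ\rho$ in case (a), and $\tr\rho_{E,2}-\tr\rho_{E_0,2}$ in case (b). It does not vanish identically on $\sigma G_L$, because $\rho_{E,2}(G_L)$ is open while $\rho_{E_0,2}$ is potentially abelian. For $\mathfrak m$, we take the product of $2\ell$ and the bad primes of the curves involved. We obtain a prime $\mathfrak p\nmid\mathfrak m$ with
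\[
N\mathfrak p\ll\bigl(\log N_E+O_K(\log\ell)\bigr)^\gamma
\]
at which the trace of Frobenius of $E$, or the difference of the traces of $E$ and $E_0$, is a nonzero multiple of $\ell$. The Hasse bound gives $\ell\le4\sqrt{N\mathfrak p}$. Hence
\[
\ell^{2/\gamma}\ll\log N_E+O_K(\log\ell),
\]
where the constant implied by $\ll$ is absolute. For $\ell$ large in terms of $K$, the last term can be absorbed into the left-hand side. The theorem follows, since $\gamma/2=4$, or $\gamma/2=1$ under GRH.
\end{proof}

\subsection{An application}

We end with an isogeny estimate in which the height does not appear.

\begin{corollary}
Let $K$ be a number field of degree $d$, and let $E$ and $E'$ be $K$-isogenous elliptic curves without complex multiplication. Then there is a $K$-isogeny $E\to E'$ of degree at most $(2+\log\rad(d_KN_E))^{C(d)}$.
\end{corollary}
\begin{proof}
A $K$-isogeny of least degree $n$ has cyclic kernel, so $\rho_E(G_K)$ fixes a point of $\mathbb P^1(\Z/n\Z)$. This set has at least $n$ elements, and $\GL_2(\widehat\Z)$ acts on it transitively. Thus $n\le I(E)$, and Theorem \ref{main} applies.
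\end{proof}

\end{document}
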